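\documentclass{amsart}

\title[Runge domains as basins of attraction]{Runge Domains as Basins of Attraction of Automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem*{corollary}{Corollary}
\newtheorem{lemma}{Lemma}

\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\def\Id{{\mathrm{Id}}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\begin{abstract}
For every pseudoconvex Runge domain $X\subset\CC^m$ we construct an automorphism of $\CC^{m+5}$, tangent to the identity, whose basin of attraction is biholomorphic to $X\times\CC^5$. In particular, basins realize the homotopy type of every connected countable finite dimensional complex. In each dimension $k\geq2$ we also construct automorphisms tangent to the identity with attracting Fatou components biholomorphic to $\CC\times\{P=1\}$, for any weighted homogeneous polynomial $P$.
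\end{abstract}

\maketitle

\section{Introduction}

Let $F$ be an automorphism of $\CC^k$ that fixes the origin $O$. By its \textit{basin of attraction} $\Omega$ we mean the set of points having a neighborhood on which $F^n\to O$ uniformly. This is the union of the Fatou components on which the iterates converge to $O$. The invariant ones among them are called \textit{attracting Fatou components}.

If $O\in\Omega$, then $\Omega$ is biholomorphic to $\CC^k$ \cite{RR}. We shall consider maps that are \textit{tangent to the identity}, that is, $DF(O)=\Id$. For these $O\notin\Omega$.

Weickert \cite{We} and Hakim \cite{Hak} found such maps with attracting domains biholomorphic to $\CC^k$. Stens\o nes and Vivas \cite{SV} obtained $(\CC^*)^{k-2}\times\CC^2$ for $k\geq3$, and left the case $k=2$ open. Bracci, Raissy and Stens\o nes \cite{BRS} obtained attracting Fatou components biholomorphic to $(\CC^*)^{k-1}\times\CC$ for all $k\geq2$, using maps whose linear part is an irrational rotation. Reppekus \cite{Re1} extended their construction. He recorded as open whether every attracting Fatou component is a product of copies of $\CC$ and $\CC^*$, and whether any other homotopy type occurs. Much more flexibility is known for wandering components \cite{BT}.

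There is one classical restriction: attracting Fatou components are pseudoconvex Runge domains \cite[Proposition 5.1]{Ue}. Our main theorem says that, up to a Euclidean factor, there is no other.

\begin{theorem}\label{main}
Let $X\subset\CC^m$ be any pseudoconvex Runge domain. There is an automorphism of $\CC^{m+5}$, tangent to the identity at $O$, whose basin is biholomorphic to $X\times\CC^5$.
\end{theorem}

The basin is then a single attracting Fatou component. One may take for $X$ a ball, a domain with fractal boundary, or a domain with infinitely generated homology.

\begin{corollary}
\textup{(a)} Every connected countable finite dimensional CW complex is homotopy equivalent to the basin of an automorphism of some $\CC^k$ tangent to the identity. If the complex is finite and has dimension $n\geq2$, one can take $k=n+6$.

\textup{(b)} Let $Z$ be a connected complex manifold. Then $Z\times\CC^r$ is biholomorphic, for some $r$, to an attracting Fatou component of an automorphism of some $\CC^k$ if and only if $Z$ is Stein and its holomorphic tangent bundle is stably trivial.
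\end{corollary}

By a theorem of Serre \cite{Se}, a pseudoconvex Runge domain in $\CC^k$ has no complex cohomology in degrees $\geq k$. So in (a) one needs $k\geq n+1$ in general.

Our second theorem covers the low dimensions and the top degree $k-1$. A polynomial $P$ is \textit{weighted homogeneous} if there are $\omega_1,\ldots,\omega_k>0$ such that $P(\lambda^{\omega_1}z_1,\ldots,\lambda^{\omega_k}z_k)=\lambda P(z)$ for $\lambda>0$.

\begin{theorem}\label{milnor}
Let $k\geq2$ and let $P\neq0$ be a weighted homogeneous polynomial on $\CC^k$.

\textup{(a)} There are an automorphism $F$ of $\CC^k$ tangent to the identity at $O$ and an open set $D$ biholomorphic to $\CC\times\{P=1\}$, such that every component of $D$ is an attracting Fatou component of $F$.

\textup{(b)} If $P$ does not depend on $z_k$, then $F$ can be chosen so that $D$ is the set of all $p\neq O$ with $F^n(p)\to O$.
\end{theorem}

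The choice $P=z_1\cdots z_{j+1}$ gives $(\CC^*)^j\times\CC^{k-j}$ for $0\leq j\leq k-1$, which is the whole range allowed by Serre's theorem. The case $j=k-2$ of (b) is the theorem of \cite{SV}, and the case $k=2$, $j=1$ of (a) gives $\CC^*\times\CC$ for a map of $\CC^2$ tangent to the identity. The choice $P=z_1^{\mu+1}+z_2^2+\cdots+z_k^2$ gives a Fatou component homotopy equivalent to a wedge of $\mu$ spheres of dimension $k-1$ \cite{Mi}. Hence other homotopy types occur in every dimension $k\geq2$. In $\CC^2$ we get products of $\CC$ with hyperbolic Riemann surfaces of arbitrarily large genus.

\section{Definitions and motivations}

A domain $X\subset\CC^m$ is pseudoconvex and Runge exactly when it contains the polynomial hull of each of its compact subsets. We shall use the hypothesis in this form. The points of an orbit will be written $x_0=x,x_1,x_2,\ldots$, and likewise for their coordinates.

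The model in \cite{SV} is the map $(z,w)\mapsto(1+\frac12zw)(z,w)$, which acts on the product $zw$ as a parabolic map in one variable. Related germs are studied in \cite{BZ,LR,Mo}. The product can be replaced by a weighted homogeneous polynomial $P$, and the orbits are then labelled by the points of $\{P=1\}$. This leads to Theorem \ref{milnor}.

In such examples everything is decided by a finite jet. To reach an arbitrary domain $X$ we need infinitely many terms of the Taylor series to matter. We shall use orbits along which most coordinates decay like $1/\log n$, so that no monomial in them is absolutely summable. Two of these coordinates also rotate, with a Liouville ratio of frequencies. A nearly resonant monomial then builds up during one long interval of time and averages out afterwards. We use each such interval to throw one unwanted point away from $O$. The idea of using Liouville numbers to produce large sums in a skew product goes back to Furstenberg \cite{Fu} and to Anosov and Katok \cite{AK}.

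We need two general lemmas. The first one prescribes jets along a line of fixed points; see \cite[Section 4.2]{Re2} for related statements.

\begin{lemma}\label{jets}
Let $A_l,B_l$ be polynomials and consider the formal map
\[
\gamma(t,\sigma)=\Big(t+\sum_{l\geq1}t^{l+1}A_l(\sigma),\ \sigma+\sum_{l\geq1}t^lB_l(\sigma)\Big).
\]
For every $N$ there is an automorphism $G$ of $\CC^2$ with $G\equiv\gamma$ modulo $t^N$.
\end{lemma}

\begin{proof}
These formal maps form a group. Let $\Gamma_l$ be the subgroup where $A_j=B_j=0$ for $j<l$. Then $\gamma\mapsto(A_l,B_l)$ is a homomorphism from $\Gamma_l$ to the additive group $\CC[\sigma]^2$, with kernel $\Gamma_{l+1}$. By induction on $l$, it is enough to show that the automorphisms of $\CC^2$ that belong to $\Gamma_l$ are mapped onto $\CC[\sigma]^2$.

Let $\beta,c\in\CC$ and $j\geq0$. The shear $(t,\sigma+\beta t^l)$ is mapped to $(0,\beta)$. The map
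\[
(t,\sigma)\mapsto\big(te^{j\mu},\ (\sigma+c)e^{-l\mu}-c\big),\qquad \mu=\beta t^l(\sigma+c)^j,
\]
preserves $\mu$, so it is an automorphism. It is mapped to $\beta V_j(c)$, where
\[
V_j(c)=\big(j(\sigma+c)^j,\ -l(\sigma+c)^{j+1}\big).
\]
The span of these vectors contains $V_j(0)=(j\sigma^j,-l\sigma^{j+1})$ and the coefficient of $c$ in $V_{j+1}(c)$, which is $((j+1)^2\sigma^j,-l(j+2)\sigma^{j+1})$. Since $(j+1)^2\neq j(j+2)$, it contains $(\sigma^j,0)$ and $(0,\sigma^{j+1})$.
\end{proof}

For $N\geq2$ the map $G$ fixes the line $\{t=0\}$ pointwise. Being injective, it also preserves the complement of this line. Therefore $G_1/t$ is an entire function without zeros, equal to $1$ on the line.

The second lemma is a form of the usual construction of Fatou coordinates.

\begin{lemma}\label{coord}
Let $F$ be an automorphism of $\CC^k$, and let $M$ be a closed $k$-dimensional complex submanifold of a Euclidean space. Let $U_1\subset U_2\subset\cdots$ be open sets with union $M$, and let $h_n:U_n\to\CC^k$ be injective holomorphic maps. Assume that on every compact $K\subset M$ the maps $f_n=h_{n+1}^{-1}\circ F\circ h_n$ are defined for large $n$, and that $\sup_K|f_n-\Id|=O(n^{-2})$. Then
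\[
D=\{p:\text{ there is a compact }K\text{ with }F^n(p)\in h_n(K)\text{ for all large }n\}
\]
is open, and $h_n^{-1}\circ F^n$ converges locally uniformly to a biholomorphism $D\to M$.
\end{lemma}

\begin{proof}
Take open sets $V\Subset V'\Subset M$. For large $r$ the compositions $f_{n-1}\circ\cdots\circ f_r$ are defined on $V'$, stay in a fixed compact set, and converge uniformly to a holomorphic map $g_r:V'\to M$. Moreover $g_r\to\Id$ uniformly on $V'$. By the Cauchy estimates and Rouch\'e's theorem, for large $r$ the map $g_r$ is injective on $V$ and $g_r(V')\supset V$.

The open set $F^{-r}(h_r(V'))$ lies in $D$, and on it $h_n^{-1}\circ F^n$ converges uniformly to $g_r\circ h_r^{-1}\circ F^r$. Any two points of $D$ lie in $F^{-r}(h_r(V))$ for some $V$ and all large $r$. So $D$ is open and the limit is holomorphic and injective. Its image contains every $V$.
\end{proof}

\section{Proof of Theorem \ref{main}}

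Our automorphism will be a skew product over a map of $\CC^2$. By Lemma \ref{jets} we can fix an automorphism $G$ such that, near the origin,
\begin{equation}\label{G}
G(t,\sigma)=\Big(\frac{t}{(1+t^3)^{1/3}},\ \frac{\sigma}{1+\sigma t^3}\Big)+O(t^{12}).
\end{equation}
It is tangent to the identity. We write $x=(t,\sigma)$.

\begin{lemma}\label{base}
The basin of $G$ is the union of three domains $B_\epsilon$, $\epsilon^3=1$, each biholomorphic to $\CC^2$. Locally uniformly on $B_\epsilon$ we have
\begin{equation}\label{rates}
t_n=\epsilon\,(n+O(1))^{-1/3},\qquad 1/\sigma_n=\log n+O(1).
\end{equation}
\end{lemma}

\begin{proof}
For $x$ near the origin with $t\neq0$, formula \eqref{G} gives
\begin{align}
t_1^{-3}&=t^{-3}+1+O(t^8),\label{tstep}\\
\sigma_1^{-1}&=\sigma^{-1}+t^3+O(t^6)\qquad\text{if }|\sigma|\geq|t|^3/2.\label{sstep}
\end{align}
Hence Lemma \ref{coord} applies with $M=\CC^2$, $U_n=\{\Re\tau>-n,\ \Re\eta>-\log n\}$ and
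\[
h_n(\tau,\eta)=\big(\epsilon(n+\tau)^{-1/3},\ (\log n+\eta)^{-1}\big).
\]
It gives a domain $B_\epsilon\cong\CC^2$ on which \eqref{rates} holds.

Conversely, let $x$ be in the basin. Then $x\neq O$, so $t_n\neq0$ for all $n$. By \eqref{tstep}, first $nt_n^3\to1$, and then $t_n^{-3}-n$ converges. Since $t_{n+1}/t_n\to1$, the sequence $n^{1/3}t_n$ tends to a cube root of unity $\epsilon$.

Suppose that $|1/\sigma_n|\leq n$ for arbitrarily large $n$. By \eqref{sstep} this inequality persists from some index on, and $1/\sigma_{n+1}-1/\sigma_n=1/n+O(n^{-2})$. So $1/\sigma_n-\log n$ converges and $x\in B_\epsilon$.

Otherwise $|\sigma_n|<1/n$ for all large $n$. Differentiating \eqref{G}, we find
\[
DG(x_n)=\operatorname{diag}\big((1+t_n^3)^{-4/3},\,1\big)+O(n^{-2}),
\]
and the diagonal matrix has norm $1$ for large $n$. So the lower right entry of $DG^n(x_r)$ is $1+O(1/r)$, uniformly in $n$. This is impossible, because $x_r$ is in the basin, where $DG^n\to0$.
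\end{proof}

Define
\[
a(x)=\frac1{G_1(x)}-\frac1t,\qquad b(x)=\sigma t^3.
\]
Both functions are entire and vanish on $\{t=0\}$. Put
\[
\theta_n=\sum_{l<n}a(x_l)=\frac1{t_n}-\frac1{t_0},\qquad \Lambda_n=\exp\Big(-\sum_{l<n}b(x_l)\Big).
\]
On $B_\epsilon$ we have $b(x_n)=\frac1{n\log n}+O\big(\frac1{n\log^2n}\big)$. So $\Lambda_n\log n$ converges locally uniformly to a holomorphic function $\Lambda$ without zeros. Together with \eqref{G} and \eqref{rates}, this gives $\theta_n=\epsilon^{-1}n^{1/3}+O(1)$ and
\begin{equation}\label{slow}
(\sigma_n,\Lambda_n)=\frac{(1,\Lambda)+o(1)}{\log n},\qquad
(\sigma_{n+1},\Lambda_{n+1})-(\sigma_n,\Lambda_n)=-\frac{(1,\Lambda)+o(1)}{n\log^2n},
\end{equation}
all locally uniformly.

Write $z=(x,s,s',w)\in\CC^2\times\CC\times\CC\times\CC^m$, and let $v\in\CC$ be one more variable. Given a real number $\alpha>0$ and an entire function $g(z)$ divisible by $ss'$, we define
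\begin{equation}\label{F}
F(z,v)=\Big(G(x),\ e^{i\alpha a-b}s,\ e^{-ia-b}s',\ e^{-b}w,\ e^{-b}\big(v+g(z)\big)\Big),
\end{equation}
where $a=a(x)$ and $b=b(x)$. This is an automorphism of $\CC^{m+5}$, because it is triangular over $G$, and it is tangent to the identity. Its orbits are given by
\begin{equation}\label{orbit}
s_n=\Lambda_ne^{i\alpha\theta_n}s,\quad s'_n=\Lambda_ne^{-i\theta_n}s',\quad w_n=\Lambda_nw,\quad v_n=\Lambda_nv+R_n[g](z),
\end{equation}
where
\[
R_n[g](z)=\Lambda_n\sum_{l<n}\frac{g(z_l)}{\Lambda_l}.
\]
Note that $R_n$ is linear in $g$ and depends on $\alpha$. Let $Y=B_1\times\CC^{m+2}$. On $Y$ the imaginary part of $\theta_n$ is locally bounded, so $z_n\to0$ locally uniformly. The next lemma computes the effect of one nearly resonant term.

\begin{lemma}\label{block}
Fix integers $p,q\geq1$ and a polynomial $\varphi$ of degree $d$ on $\CC^m$, and let $\kappa=p+q+d$. For $0<\delta<1$ take $\alpha=(q+\delta)/p$ and $L=\log\delta^{-3}$, and put
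\[
g_\delta(z)=L^\kappa\,\big(e^{i\delta a(x)}-1\big)\,s^p(s')^q\,\sigma^d\varphi(w/\sigma),\qquad n(\delta)=\lfloor\pi^3\delta^{-3}\rfloor.
\]
For fixed $\delta$ we have $R_n[g_\delta]\to0$ locally uniformly on $Y$ as $n\to\infty$. As $\delta\to0$, the entire functions $g_\delta$ tend to $0$ locally uniformly on $\CC^{m+4}$, and
\[
\sup_n|R_n[g_\delta]|\leq3|H|+o(1),\qquad R_{n(\delta)}[g_\delta]=-2H+o(1)
\]
locally uniformly on $Y$, where $H(z)=(\Lambda s)^p(\Lambda s')^q\varphi(\Lambda w)$.
\end{lemma}

\begin{proof}
We have $g_\delta\to0$ because $\delta L^\kappa\to0$. All the estimates below are uniform on a fixed compact subset of $Y$. Since $p\alpha-q=\delta$, formula \eqref{orbit} gives
\[
R_n[g_\delta]=L^\kappa\Lambda_nS_n,\qquad S_n=\sum_{l<n}(E_{l+1}-E_l)A_l,
\]
where
\[
E_l=e^{i\delta\theta_l},\qquad A_l=s^p(s')^q\Lambda_l^{p+q-1}\sigma_l^d\varphi(\Lambda_lw/\sigma_l).
\]
The number $A_l$ does not depend on $\delta$. It is a homogeneous polynomial of degree $\kappa-1\geq1$ in $(\sigma_l,\Lambda_l)$, whose value at $(1,\Lambda)$ is $A=H/\Lambda$. By \eqref{slow} and Euler's identity,
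\begin{equation}\label{A}
A_l=\frac{A+o(1)}{(\log l)^{\kappa-1}},\qquad A_{l+1}-A_l=-\frac{(\kappa-1)A+o(1)}{l(\log l)^{\kappa}}\qquad(l\to\infty).
\end{equation}
In particular $\sum|A_{l+1}-A_l|$ is bounded. Also $\theta_l=l^{1/3}+O(1)$, so $|E_l|=1+O(\delta)$ uniformly in $l$. For any constant $c$ and any $r\leq n$, summation by parts gives
\begin{equation}\label{abel}
S_n-S_r=(E_n-c)A_n-(E_r-c)A_r-\sum_{r\leq l<n}(E_{l+1}-c)(A_{l+1}-A_l).
\end{equation}
With $r=0$ and $c=1$ we get $|S_n|\leq C\max_{l\leq n}|E_l-1|$. So $S_n$ is bounded, and $R_n[g_\delta]\to0$ for fixed $\delta$.

Now let $\delta\to0$ and put $\nu=\lfloor\delta^{-3}L^{-3\kappa-3}\rfloor$. Then $\log\nu/L\to1$. For $l\leq\nu$ we have $E_l-1=O(\delta\nu^{1/3})=O(L^{-\kappa-1})$. Therefore
\[
S_n=O(L^{-\kappa-1})\quad\text{and}\quad R_n[g_\delta]=O(1/L)\qquad\text{for }n\leq\nu.
\]
For $n\geq\nu$ we use \eqref{abel} with $r=\nu$ and $c=0$. By \eqref{A}, each of $|A_n|$, $|A_\nu|$ and $\sum_{l\geq\nu}|A_{l+1}-A_l|$ is at most $(|A|+o(1))L^{1-\kappa}$. Since $|\Lambda_n|\leq(|\Lambda|+o(1))/L$, we obtain $|R_n[g_\delta]|\leq3|H|+o(1)$.

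Finally take $n=n(\delta)$. Then $E_n\to-1$ and $E_\nu\to1$. Both $A_n$ and $A_\nu$ equal $(A+o(1))L^{1-\kappa}$. The sum in \eqref{abel} is $O(L^{-\kappa}\log(n/\nu))=O(L^{-\kappa}\log L)$. Hence $S_n=(-2A+o(1))L^{1-\kappa}$, and $\Lambda_n=(\Lambda+o(1))/L$ gives the last assertion.
\end{proof}

Let $Y_X=\{z\in Y:\Lambda(x)w\in X\}$. The map $(x,s,s',w)\mapsto(x,s,s',\Lambda(x)w)$ is a biholomorphism from $Y_X$ onto $B_1\times\CC^2\times X\cong X\times\CC^4$.

\begin{lemma}\label{select}
There are $\alpha>0$ and an entire function $g$ divisible by $ss'$ such that $R_n[g]\to0$ locally uniformly on $Y_X$, while $R_n[g](z)\not\to0$ for all $z$ in a dense subset of $Y\setminus Y_X$.
\end{lemma}

\begin{proof}
If $X=\CC^m$, take $g=0$. Otherwise choose compact sets $K_1\subset K_2\subset\cdots\subset Y_X$ whose interiors cover $Y_X$. Choose a dense sequence $z^1,z^2,\ldots$ in $Y\setminus Y_X$ such that $ss'\neq0$ at each of its points and each point occurs infinitely often.

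Fix $j,p,q\geq1$. The map $z\mapsto\Lambda(x)w$ sends $K_j$ to a compact subset of $X$, and sends $z^j$ to a point outside $X$. So some polynomial has larger modulus at that point than anywhere on that compact set. Taking for $\varphi$ a multiple of a high power of it, we get $|H(z^j)|=1$ and $|H|\leq2^{-j-2}$ on $K_j$. By Lemma \ref{block} there is $\delta_0(j,p,q)\in(0,1/p)$ such that, whenever $0<\delta=p\alpha-q<\delta_0(j,p,q)$,
\begin{equation}\label{three}
\sup_{|z|\leq p}|g_\delta|\leq\frac1p,\qquad \sup_n\sup_{K_j}|R_n[g_\delta]|\leq2^{-j},\qquad |R_{n(\delta)}[g_\delta](z^j)|\geq1.
\end{equation}

For each $j$ and $p_0$, the set of $\alpha>0$ satisfying $0<p\alpha-q<\delta_0(j,p,q)$ for some $p\geq p_0$ and $q\geq1$ is open and dense. By Baire's theorem some $\alpha$ lies in all these sets, and we fix it. For every $j$ we now have functions $g_\delta$ satisfying \eqref{three} with $p$, and hence $n(\delta)$, as large as we please. Among them we choose inductively a function $g_j$, with time $n_j=n(\delta)>j$, such that
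\begin{enumerate}
\item[(i)] $|g_j|\leq2^{-j}$ on $\{|z|\leq j\}$;
\item[(ii)] $|R_{n_j}[g_1+\cdots+g_{j-1}](z^j)|\leq1/4$;
\item[(iii)] $|R_{n_l}[g_j](z^l)|\leq2^{-j-1}$ for all $l<j$.
\end{enumerate}
Condition (ii) holds when $n_j$ is large, by the first assertion of Lemma \ref{block}. Condition (iii) holds when $p$ is large, since it involves the values of $g_j$ at finitely many points fixed in advance.

By (i), the sum $g=\sum g_j$ is entire, and it is divisible by $ss'$. On $K_J$ we have
\[
|R_n[g]|\leq|R_n[g_1+\cdots+g_J]|+2^{-J},
\]
and the first term tends to $0$ uniformly. Hence $R_n[g]\to0$ locally uniformly on $Y_X$. On the other hand, \eqref{three}, (ii) and (iii) give $|R_{n_j}[g](z^j)|\geq1/2$ for all $j$. Since each point of the sequence occurs infinitely often, $R_n[g]$ does not tend to $0$ at any of them.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Define $F$ by \eqref{F}, with $\alpha$ and $g$ from Lemma \ref{select}. We claim that its basin is $\Omega=Y_X\times\CC$, which is biholomorphic to $X\times\CC^5$. The inclusion $Y_X\times\CC\subset\Omega$ follows from \eqref{orbit} and Lemma \ref{select}.

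Let $(z,v)\in\Omega$. Then $x$ is in the basin of $G$, so $x\in B_\epsilon$ for some $\epsilon$. If $\epsilon\neq1$, then $\Im\theta_n=\pm\frac{\sqrt3}2n^{1/3}+O(1)$. By \eqref{orbit} and \eqref{slow}, at every nearby point with $ss'\neq0$ either $s_n$ or $s'_n$ tends to infinity. This is impossible, so $z\in Y$. If $z\notin Y_X$, then Lemma \ref{select} gives points arbitrarily close to $(z,v)$ at which $v_n\not\to0$, which is again impossible. Hence $z\in Y_X$.
\end{proof}

\begin{proof}[Proof of the Corollary]
(a) The complex is homotopy equivalent to a countable simplicial complex of the same dimension, which can be taken finite if the given one is \cite[Theorem 2C.5]{Ha}. The mapping telescope of an exhaustion by finite subcomplexes is locally finite and finite dimensional, so it embeds as a closed polyhedron in some $\RR^m$. An open regular neighborhood $U$ of it has the required homotopy type. Choose a smooth function $\rho\geq0$ on $\RR^m$ with $\{\rho>0\}=U$ and with Hessian of norm at most $1$. Then $|\Im w|^2-\rho(\Re w)$ is plurisubharmonic on $\CC^m$. The set $X$ where it is negative is therefore a pseudoconvex Runge domain. It deformation retracts onto $U$, and Theorem \ref{main} applies.

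For finite complexes we use a theorem of Cieliebak and Eliashberg \cite[Theorem 1.2]{CE}. It says that a compact smooth domain $W\subset\CC^m$, $m\geq3$, is isotopic to a polynomially convex one if it has a defining Morse function without critical points of index $>m$, and $H_m(W)$ vanishes with all coefficients. A finite simplicial complex of dimension $n$ embeds in $\CC^{n+1}$, and a smooth regular neighborhood of it is built from handles of index at most $n$. So the theorem applies with $m=n+1$. We take for $X$ the interior of the resulting polynomially convex domain.

(b) An attracting Fatou component is a pseudoconvex domain in $\CC^k$, so it is Stein and has trivial tangent bundle. This gives the necessity. Conversely, embed $Z$ properly in $\CC^m$. Its normal bundle is stably trivial, so it becomes trivial after we increase $m$. By a theorem of Forstneri\v c and Wold \cite[Theorem 1.1]{FW}, the total space of the normal bundle of a closed submanifold of positive codimension in $\CC^m$, $m\geq2$, is biholomorphic to a Runge domain in $\CC^m$. This domain is Stein and biholomorphic to $Z\times\CC^{m-\dim Z}$, and Theorem \ref{main} applies to it.
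\end{proof}

\section{Proof of Theorem \ref{milnor}}

For $\Re\lambda>0$ write $\lambda\star z=(\lambda^{\omega_1}z_1,\ldots,\lambda^{\omega_k}z_k)$, with principal powers. The hypersurface $\{P=1\}$ is smooth by Euler's identity. Consider the germ
\[
f(z)=(1+P(z))^{-1}\star z.
\]
It is tangent to the identity and satisfies $1/(P\circ f)=1/P+1$. Put $\omega=\min\omega_j$ and $L=6+\max\omega_j$, and fix an integer $N\geq\max(L,\,1+2L/\omega)$.

Every invertible finite jet at a point of $\CC^k$, $k\geq2$, is the jet of an automorphism \cite{We,Fo}. Let $F$ be any automorphism with $F-f=O(|z|^N)$.

\begin{lemma}\label{fast}
There is an open set $D$ biholomorphic to $\CC\times\{P=1\}$, with invariant components, on which $|F^n|=O(n^{-\omega})$ locally uniformly. A point $p\neq O$, with orbit $p_n$, belongs to $D$ in each of the following cases:
\begin{enumerate}
\item[(i)] $p_n\to O$, $F(p_n)-f(p_n)=O(n^{-L})$, and $|P(p_n)|\geq n^{-2}$ for infinitely many $n$;
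\item[(ii)] $|p_n|=O(n^{-\omega/2})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $z$ be near $O$ and let $n$ be large. Suppose that $|P(z)|\geq n^{-2}$ and that $e=F(z)-f(z)$ is $O(n^{-L})$. Put $\tau=1/P(z)$ and $\tau'=1/P(F(z))$. Then
\begin{equation}\label{tau}
\tau'=\tau+1+O(n^{4-L})=\tau+1+O(n^{-2}).
\end{equation}
If also $\tau=n+O(1)$, then the points $\xi=\tau\star z$ and $\xi'=\tau'\star F(z)$ lie on $\{P=1\}$ and satisfy
\begin{equation}\label{xi}
\xi'=\frac{\tau'}{\tau+1}\star\xi+\tau'\star e=\xi+O\big(n^{-2}(1+|\xi|)\big).
\end{equation}

Take $M=\CC\times\{P=1\}$, $U_n=\{(\zeta,\xi)\in M:\Re\zeta>-n\}$ and $h_n(\zeta,\xi)=(n+\zeta)^{-1}\star\xi$. The map $h_n$ is a biholomorphism from $U_n$ onto $\{\Re P>0\}$, and $|h_n|=O(n^{-\omega})$ on compact sets. By \eqref{tau} and \eqref{xi}, Lemma \ref{coord} applies and gives $D\cong M$. Since $h_{n+1}(\zeta,\xi)=h_n(\zeta+1,\xi)$, the biholomorphism conjugates $F$ to $(\zeta,\xi)\mapsto(\zeta+1,\xi)$. So the components of $D$ are invariant.

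In case (i) put $\tau_n=1/P(p_n)$. By \eqref{tau}, once the inequality $|\tau_n|\leq n^2$ holds at a large index it holds from then on, and $\tau_n-n$ converges. By \eqref{xi}, the sequence $\tau_n\star p_n$ is bounded. Hence $p\in D$.

In case (ii) the first two conditions of (i) hold by the choice of $N$. If the third one failed, then for all large $n$ we would have
\[
|p_{n+1}-p_n|\leq C|p_n|\big(|P(p_n)|+|p_n|^{N-1}\big)\leq C'n^{-2}|p_n|.
\]
Since $p_n\neq O$ and $\sum n^{-2}<\infty$, the orbit could not tend to $O$.
\end{proof}

It remains to see that no Fatou component extends beyond $D$. In \cite{BRS} the corresponding step uses the Brjuno condition to produce invariant discs. Here we use the rate of convergence.

\begin{proof}[Proof of Theorem \ref{milnor}]
(a) Let $V$ be a Fatou component that meets $D$. By the identity principle $F^n\to O$ locally uniformly on $V$, so $O\notin V$. Suppose that $V\not\subset D$. Take $q\in D$ very close to a point of $V\cap\partial D$, let $p$ be a point of $\CC^k\setminus D$ nearest to $q$, and put $r=|p-q|$. The open ball of radius $r$ about $q$ lies in $D$, and the closed ball of radius $2r$ lies in $V$.

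On the complex line through $q$ and $p$, consider the circles about $q$ of radii $r/2$, $r$ and $2r$. We have $|F^n|=O(n^{-\omega})$ on the first and $|F^n|=O(1)$ on the third. By Hadamard's three circles theorem, $|F^n(p)|=O(n^{-\omega/2})$. Lemma \ref{fast}(ii) gives $p\in D$, a contradiction. Hence the components of $D$ are Fatou components.

(b) We may take $\omega_k=1$. As in \cite{SV}, we lift a map of $\CC^2$ through the projection $\Pi(z)=(P(z),z_k)$. By Lemma \ref{jets} there is an automorphism $G$ of $\CC^2$ with
\[
G(t,\sigma)\equiv\Big(\frac t{1+t},\ \frac\sigma{1+t}\Big)\quad\text{modulo }t^{N+1}.
\]
Write $G_1=te^{u}$, where $u$ is entire and vanishes on $\{t=0\}$, and define
\[
F(z)=\big(e^{\omega_1u(\Pi(z))}z_1,\ \ldots,\ e^{\omega_{k-1}u(\Pi(z))}z_{k-1},\ G_2(\Pi(z))\big).
\]
Then $\Pi\circ F=G\circ\Pi$. So $\Pi(z)$, and then $z$, can be recovered holomorphically from $F(z)$, and $F$ is an automorphism. It fixes $\{P=0\}$ pointwise, and $F-f=O(P^N)$ near $O$. In particular part (a) applies to $F$.

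Let $p\neq O$ and $p_n\to O$. Then $P(p_n)\neq0$ for all $n$, and $1/P(p_{n+1})-1/P(p_n)\to1$. Hence $nP(p_n)\to1$ and $F(p_n)-f(p_n)=O(n^{-N})$. By Lemma \ref{fast}(i), $p\in D$.
\end{proof}

\begin{remark}
The Euclidean factor in Theorem \ref{main} cannot be removed altogether. A basin always has a nontrivial automorphism, namely $F$, and there are strictly convex domains that have none \cite{BSW}. We do not know whether $\CC^5$ can be replaced by $\CC$.
\end{remark}

\begin{remark}
In \cite{SV} the basin is defined by pointwise convergence, and Theorem \ref{milnor}(b) holds in that sense too. In Theorem \ref{main} some points outside $\Omega$ also converge to $O$, for instance those with $z\in Y\setminus Y_X$ and $s=0$. They do not belong to the Fatou set.
\end{remark}

\begin{remark}
In Theorem \ref{milnor}(a) we have not excluded further Fatou components on which the orbits tend to $O$ more slowly than $O(n^{-\omega/2})$. In particular, we do not decide whether the whole basin of an automorphism of $\CC^2$ tangent to the identity can be biholomorphic to $\CC^*\times\CC$.
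\end{remark}

\end{document}
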